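\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Adj}{\operatorname{Adj}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ty}[2]{\mathtt{#1}_{#2}}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Sharp Kazhdan constants over $\Z$]{Sharp Kazhdan constants for classical groups\\ over the integers}
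\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Kazhdan constant of $\SL_n(\Z)$ with respect to the elementary
matrices exactly, for every $n\ge 200$. It is attained in the permutation
representation on $\F_2^n$. For Chevalley groups over the integers of all four
classical types we prove that $\kappa^{-2}=n/2+O(1)$, with explicit constants.
The method is an induction on the rank, driven by the spectral measures of
vectors fixed by $\SL_{n-1}(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$. The
\emph{Kazhdan constant} $\kappa(G,S)$ is the infimum of
$\max_{s\in S}\|sv-v\|$, taken over unit vectors $v$ in unitary representations
of $G$ without non-zero invariant vectors. The group has property $T$ when this
number is positive, which by the work of Kazhdan \cite{Kaz} is the case for
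$\SL_n(\Z)$ with $n\ge3$.

Exact values are rare for infinite groups; the known examples come from
$\widetilde A_2$ buildings \cite{CMS}. Serre asked for the constant of
$\SL_3(\Z)$, see \cite[Chapter 1]{HV}. Let $\kappa_n$ be the Kazhdan constant of
$\SL_n(\Z)$ with respect to the elementary matrices $x_{ij}^{\pm1}$. Following
partial results of Burger \cite{Bur}, Shalom \cite{Sha} bounded $\kappa_n$ from
below, and recorded \.Zuk's upper bound $\kappa_n\le\sqrt{2/n}$. Kassabov
\cite{Kas} showed that $n^{-1/2}$ is the correct order of magnitude. Using
Ozawa's criterion \cite{Oza} and a computer, Kaluba--Kielak--Nowak \cite{KKN}
came within an asymptotic factor of $2$ of \.Zuk's bound. Kaluba--Kielak
\cite{KK} then treated the elementary Chevalley groups over $\Z$ of all types,
with their Steinberg generators.

\medskip
The purpose of this paper is to close the remaining gap. Let $\mu_n$ be the least
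eigenvalue of the symmetric tridiagonal $(n-1)\times(n-1)$ matrix $M_n$ with
\[
 (M_n)_{j,j}=2j(n+1),\qquad (M_n)_{j,j+1}=2(j+1)\sqrt{j(n-j-1)}.
\]

\begin{thmx}\label{A}
For every $n\ge200$ we have
\[
 \kappa_n=\sqrt{\frac{\mu_n}{n(n-1)}},
\]
and the infimum defining $\kappa_n$ is attained by a function on
$\F_2^n\smallsetminus\{0\}$ that depends only on the Hamming weight. Moreover,
\[
 \frac2n\Big(1-\frac2{n-5.8}\Big)\le\kappa_n^2\le\frac2n\Big(1-\frac2{n-5}\Big).
\]
\end{thmx}

In particular, for $n\ge 200$ the random walk on $\SL_n(\F_2)$ generated by the
elementary matrices has spectral gap exactly $\mu_n/(2n(n-1))$.

\begin{thmx}\label{B}
Let $G$ be an elementary Chevalley group over $\Z$ of a type listed in
Table~\ref{tab}, and let $S$ be its set of Steinberg generators. Then
$\kappa(G,S)^{-2}$ is at most the number in the last column. For the classical
types we also have $\kappa(G,S)^{-2}\ge n/2$, and so
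$\kappa(G,S)\sim\sqrt{2/n}$ as $n\to\infty$.
\end{thmx}

\begin{table}[h]
\begin{tabular}{@{}llrr@{}}\toprule
 &&\multicolumn{2}{c}{upper bound for $\kappa^{-2}$}\\\cmidrule(){3-4}
 type&$n$&from \cite{KKN,KK}&Theorem~\ref{B}\\\midrule
 $\ty A{n-1}$&$n\ge6$&$2n(n-1)/(n-2)$&$n/2+8$\\
 $\ty Dn$&$n\ge4$&$3.66\,n(n-1)/(n-2)$&$n/2+17$\\
 $\ty Bn,\ \ty Cn$&$n\ge16$&$8.17\,n^2/(n-1)$&$n/2+32$\\\midrule
 $\ty E6$&&$26.3$&$15.4$\\
 $\ty E7$&&$28.8$&$16.7$\\
 $\ty E8$&&$31.3$&$20.6$\\\bottomrule\addlinespace
\end{tabular}
\caption{Bounds for Kazhdan constants; the earlier ones are rounded up. For
$\SL_6(\Z)$ a direct computation is mentioned in \cite{KKN}, and we do not claim
to improve on it.}\label{tab}
\end{table}

We have not optimised the threshold in Theorem~\ref{A}, but some threshold is
necessary: $\mu_3=12-4\sqrt2$, so for $n=3$ the formula would contradict \.Zuk's
bound. Serre's question for $\SL_3(\Z)$ remains open, as do the exact values in
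types $\mathtt B$, $\mathtt C$ and $\mathtt D$. For types absent from the table
we do not improve on \cite{KK}.

The idea of the proof is as follows. Average the Laplacian over the $n$ standard
copies of $\SL_{n-1}(\Z)$. Then its spectral gap grows faster than linearly in
$n$, unless the bottom eigenvector is close to the span of the vectors fixed by
these subgroups. Such fixed vectors are rigid enough for the eigenvalue equation
to be analysed on them. Morally, they have energy $2n-4$ or more, except in the
representation on $\F_2^n$, where the coincidence $e_i+e_j=e_i-e_j$ lowers the
energy to $2n-6$.

\subsection*{Related work}
The averaging over subgroups of corank one is borrowed from the study of Kac's
walk by Janvresse \cite{Jan} and Carlen--Carvalho--Loss \cite{CCL}. Spectral
measures of unipotent subgroups were used to bound Kazhdan constants in
\cite{Bur,Sha,Kas}, and angles between fixed subspaces in \cite{DJ,EJ}. The
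averaging of squared Laplacians in Section~\ref{sec:chev} follows \cite{KKN,KK},
and goes back in another setting to Knabe \cite{Kna}.

Theorem~\ref{A} resembles Aldous' spectral gap conjecture, proved in \cite{CLR},
in that one small representation determines the gap. The walk on
$\F_2^n\smallsetminus\{0\}$ was studied by Chung--Graham \cite{CG}; see
\cite{BO,PS} for recent work on mixing times of transvection walks. The recent
papers \cite{LY,Yao} concern a different question, in which the generating set
varies.

\section{Laplacians and invariant measures}

\subsection{Spectral gaps}
Let $G$ be an elementary Chevalley group over $\Z$ of type $\Omega$, with
$S=\{x_\alpha(\pm1):\alpha\in\Omega\}$, as in \cite[Section 3]{KK}. Put
\[
 \Delta_\alpha=2-x_\alpha(1)-x_\alpha(-1),\qquad
 \Delta=\sum_{\alpha\in\Omega}\Delta_\alpha .
\]
Inequalities in the group ring are understood to hold in every unitary
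representation. The \emph{spectral gap} is the largest $\lambda$ with
$\Delta^2\ge\lambda\Delta$. Since
$\ip{\Delta v,v}=\sum_\alpha\|x_\alpha(1)v-v\|^2$, we have
$\kappa^{-2}\le|\Omega|/\lambda$.

Let $\lambda_n$ be the spectral gap of $\SL_n(\Z)$. In this case equality holds:
\[
 K_n:=\kappa_n^{-2}=n(n-1)/\lambda_n.
\]
Indeed, given a representation and a vector $v$, take the direct sum of the
twists of the representation by all permutations of coordinates. The vector
$(v,\dots,v)$ is then moved by the same amount by all generators.

For $\Omega$ simply laced, let $\gamma(\Omega)$ be the number of subsystems of
type $\ty A2$ through a given root. It equals $n-2$ for $\ty A{n-1}$, $2(n-2)$
for $\ty Dn$, and $10,16,28$ for $\ty E6,\ty E7,\ty E8$. Let $\Adj$ be the sum of
$\Delta_\alpha\Delta_\beta$ over ordered pairs of roots that are neither
proportional nor orthogonal. We will use the following computer-assisted results.

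\begin{thm}[{\cite[Table 1.1 and Section 3]{KK}}]\label{input}\
\begin{enumerate}
\item $K_4\le9.12$ and $K_5\le7.44$.
\item If $\Omega$ is irreducible and simply laced, then
 $\Adj\ge0.2739\,\gamma(\Omega)\Delta$.
\item In types $\ty Bn$ and $\ty Cn$ with $n\ge3$ we have
 $\kappa^{-2}\le8.17\,n^2/(n-1)$.
\end{enumerate}
\end{thm}

\subsection{Measures on tori}
For $\xi\in\T^k$ put $X(\xi)=\sum_jh(\xi_j)$, where $h(t)=2-2\cos2\pi t$. Set
\[
 \delta_k=(2^k-1)^{-1/2},\qquad
 \Gamma_5=6,\quad\Gamma_6=4,\quad\Gamma_k=3\ \text{ for }k\ge7.
\]

\begin{lem}\label{measure}
Let $k\ge5$, and let $\nu$ be an $\SL_k(\Z)$-invariant probability measure on
$\T^k$ with $\nu(\{0\})=0$. Then
\begin{enumerate}
\item $|\int e^{2\pi i\xi_1}\,d\nu|\le\delta_k^2$;
\item $\nu(\xi_1=\dots=\xi_{k-1}=0)\le\delta_k^2$;
\item $\int(2k-X)^2X^{-1}\,d\nu\le\Gamma_k$.
\end{enumerate}
\end{lem}

\begin{proof}
We recall the classification of invariant measures, cf.\ \cite{Bur}. Atoms have
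finite orbits, so they are torsion points, and the points of a given order form
one orbit. The Fourier coefficients of the atomless part are constant on orbits,
and non-zero orbits in $\Z^k$ have positive density; by Wiener's lemma this part
is a multiple of Haar measure. Hence it suffices to treat Haar measure and the
uniform measures $\nu_N$ on points of order $N\ge2$.

There are $J_k(N)=N^k\prod_{p\mid N}(1-p^{-k})\ge2^k-1$ points of order $N$. For
$\nu_N$, the integral in (1) is $0$ or $\pm1/J_k(N)$ by M\"obius inversion, and
the measure in (2) is $J_1(N)/J_k(N)\le\delta_k^2$. For Haar measure both vanish.

In (3), the case of Haar measure follows from the others by lower semicontinuity.
Fix $N$, put $\alpha=1/N$, and let $\Ex$ be the average over all $N$-torsion
points. Write $X_k$ for $X$ in dimension $k$, and set
\[
 g_k=\Ex[X_k^{-1};X_k>0],\qquad y_k=4k^2g_k-2k.
\]
As $\Ex X_k=2k$, the integral in (3) is at most
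\begin{equation}\label{yk}
 \frac{N^k}{J_k(N)}\,(y_k+4k\alpha^k)\le\zeta(k)\,(y_k+4k\alpha^k).
\end{equation}

\emph{The case $N=2$.} The integral equals the left side of \eqref{yk}, and also
$(2^k-1)^{-1}\sum_{b\ge1}\binom kb(k-2b)^2/b$. For $k=5,\dots,10$ its values,
truncated, are $2.24$, $2.63$, $2.86$, $2.96$, $2.97$, $2.93$, and $y_{10}<2.9$.
Conditioning on the last coordinate gives
$g_{k+1}=\frac12g_k+\frac12\Ex(X_k+4)^{-1}\le\frac12g_k+\frac1{4(k+1)}$, that is,
\[
 y_{k+1}\le\frac{(k+1)^2}{2k^2}\,y_k+\frac{k+1}k .
\]
So $y_k<2.9$ for all $k\ge10$, and \eqref{yk} is less than $3$.

\emph{The case $N\ge3$.} We first show that $g_3\le\frac12$. The function
$p(t)=\Ex e^{-th}$ decreases from $1$ to $\alpha$, and $-p'=\Ex[he^{-th}]$ is at
least $B(p)$, the minimum of $\Ex[hw]$ over functions $0\le w\le1$ with
$\Ex w=p$. At $p=(2r+1)/N\le1$, with $r\in\Z$, the product formula for the sine
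gives
\[
 B(p)=2p-\frac{2\sin\pi p}{N\sin\pi\alpha}
 =2p\Big(1-\prod_{l\ge1}\frac{l^2-p^2}{l^2-\alpha^2}\Big)
 \ge2p\,\frac{p^2-\alpha^2}{1-\alpha^2}\ge2p(p^2-\alpha^2).
\]
Since $B(1)=2$, the resulting inequality holds also at $p=1$. Between these
points $B$ is linear and $2p(p^2-\alpha^2)$ is convex, so it holds on
$[\alpha,1]$. Therefore
\[
 g_3=\int_0^\infty(p^3-\alpha^3)\,dt
 \le\int_\alpha^1\frac{p^3-\alpha^3}{2p(p^2-\alpha^2)}\,dp
 \le\frac12\int_\alpha^1\Big(1+\frac{\alpha^2}{p^2}\Big)dp\le\frac12 .
\]

Next, $\Ex h=2$ and $\Ex h^2=6$. These are also the moments of the law with
masses $\frac13$ at $0$ and $\frac23$ at $3$. For $Y>0$ the function
\[
 \frac1{Y+h}+\frac{h(h-3)^2}{Y(Y+3)^2(Y+h)}
\]
is a quadratic polynomial in $h$, whence
$\Ex(Y+h)^{-1}\le\frac13Y^{-1}+\frac23(Y+3)^{-1}$. Applying this to one
coordinate at a time, we bound $\Ex(X_k+3)^{-1}$ by the corresponding binomial
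expectation, which is at most $\frac1{2(k+1)}$. Since $g_1=(N^2-1)/(12N)$, we get
\[
 g_{k+1}\le\tfrac13g_k+\tfrac23\Ex(X_k+3)^{-1}+\alpha^kg_1
 \le\tfrac13g_k+\tfrac1{3(k+1)}+\tfrac14\,3^{-k}.
\]
Thus $g_4,g_5,g_6,g_7$ are at most $0.2593$, $0.1562$, $0.1087$, $0.0842$, so
$y_5\le5.62$, $y_6\le3.66$ and $y_7\le2.6$. The recursion reads
\[
 y_{k+1}\le\frac{(k+1)^2}{3k^2}\,y_k+\frac{2(k+1)}{3k}+(k+1)^23^{-k},
\]
so $y_k\le2.6$ for all $k\ge7$. Now (3) follows from \eqref{yk}.
\end{proof}

\section{Special linear groups}

In this section $G=\SL_n(\Z)$ with $n\ge6$, and
\[
 k=n-1,\qquad\delta=\delta_k,\qquad c=\sqrt2\,\delta.
\]
Throughout, $V$ is a unitary representation without non-zero invariant vectors.
We write $\sigma$ for the representation on functions of mean zero on
$\F_2^n\smallsetminus\{0\}$. It is irreducible, since the action is doubly
transitive. The Fourier transform identifies it with its twist by the
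inverse-transpose automorphism.

\subsection{Fixed subspaces}
Let $H_i\cong\SL_k(\Z)$ be generated by the $x_{jl}$ with $j,l\ne i$. It
normalises the groups $R_i=\ip{x_{ij}:j\ne i}$ and $C_i=\ip{x_{ji}:j\ne i}$, both
isomorphic to $\Z^k$. For primitive $y\in\Z^n$ let $G_y$ be its stabiliser, so
that $G_{e_i}=R_i\rtimes H_i$. Let
\[
 P_i,\qquad E_y,\qquad F_y
\]
be the orthogonal projections onto the vectors fixed by $H_i$, by $G_y$, and by
the transpose of $G_y$, respectively. Put $E_i=E_{e_i}$ and $F_i=F_{e_i}$.
Twisting by the inverse transpose preserves $\Delta$, and exchanges $E$ with $F$
and $R_i$ with $C_i$. So every statement below has a dual version.

If $u\in\ran P_i$, then $E_iu$ is the projection of $u$ onto the $R_i$-fixed
vectors. Hence the spectral measure of $u-E_iu$ with respect to $R_i$ is
$\SL_k(\Z)$-invariant, has total mass $\|u-E_iu\|^2$, and has no atom at $0$.
Thus Lemma~\ref{measure} applies to it.

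\begin{lem}\label{density}
If $y,y'$ are two members of a basis of $\Z^n$, then $\|E_yE_{y'}\|\le\delta^2$.
If $V$ does not contain $\sigma$, then
$\|E_{e_i+e_j}E_{e_i-e_j}\|\le2\delta^2$.
\end{lem}

\begin{proof}
Let $u,u'\in\ran E_1$ be unit vectors. For primitive $y=ge_1$ put $u[y]=gu$ and
$\psi(y)=\ip{u[y],u'}$. The function $\psi$ is constant on $G_{e_1}$-orbits.
Apart from $\pm e_1$, these orbits are the sets $O(a,r)$, with $r\ge1$ and
$a\in(\Z/r)^\times$, of vectors with $\gcd(y_2,\dots,y_n)=r$ and
$y_1\equiv a\bmod r$. Write $\psi(a,r)$ for the value on $O(a,r)$. After a change
of basis, our task is to bound $|\psi(1,1)|$ and $|\psi(1,2)|$, respectively.

By M\"obius inversion, $O(a,r)$ has density $r^{-n}/\zeta(k)$ along the dilates
of any parallelepiped centred at $0$. The upper density of the union of the
orbits with $r>r_0$ tends to $0$ as $r_0\to\infty$.

For $q\in\{1,2\}$ let $\Lambda_q=\{g\in G:ge_1\equiv e_1\bmod q\}$. Let $\bar u$
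be a weak limit point, as $M\to\infty$, of
\[
 (2M)^{-n}\sum\{u[y]:y\in\Lambda_qe_1\cap[-M,M]^n\}.
\]
For every $g\in\Lambda_q$, the statement about densities gives
\begin{equation}\label{avg}
 \ip{g\bar u,u'}=\frac1{\zeta(k)}\sum_{q\mid r}r^{-n}\sum_a\psi(a,r).
\end{equation}
The right side does not depend on $g$. Taking $u'=u$, we see that
$g\bar u-\bar u$ is orthogonal to $\Lambda_qu$. It also lies in the closed span
of $\Lambda_qu$, so $\bar u$ is fixed by $\Lambda_q$. If $q=1$, this forces
$\bar u=0$. The same is true for $q=2$ when $V$ does not contain $\sigma$,
because $\ell^2(G/\Lambda_2)=1\oplus\sigma$.

So \eqref{avg} vanishes. We isolate the term $r=q$, and use
$\zeta(k)-1\le\frac32\,2^{-k}$, valid for $k\ge5$. This yields, respectively,
\[
 |\psi(1,1)|\le\sum_{r\ge2}(r-1)r^{-n}\le\zeta(k)-1-2^{-n}\le\delta^2,\qquad
 |\psi(1,2)|\le\sum_{l\ge2}l^{1-n}\le2\delta^2.\qedhere
\]
\end{proof}

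\begin{lem}\label{angles}
We have $\|E_iF_i\|\le c$. Moreover, consider the family of projections
\[
 P_i\quad(1\le i\le n),\qquad E_{e_i\pm e_j},\ F_{e_i\pm e_j}\quad(i<j).
\]
The product of two distinct members has norm at most $3\delta$. The only possible
exceptions are the pairs $E_{e_i+e_j},E_{e_i-e_j}$ and $F_{e_i+e_j},F_{e_i-e_j}$,
and these are exceptional only if $V$ contains $\sigma$.
\end{lem}

\begin{proof}
Let $u\in\ran E_1$ be a unit vector. Lemma~\ref{measure}(1), applied to $C_1$,
shows that $\ip{x_{21}u,u}$ is within $\delta^2$ of $\|F_1u\|^2$. By
Lemma~\ref{density} it is also within $\delta^2$ of $0$. Hence
$\|F_1E_1\|\le c$, and likewise for every $i$.

The groups $G_y\cap R_i$, and $H_j\cap R_i$ for $j\ne i$, are direct summands of
$R_i$ of corank at most one. By Lemma~\ref{measure}(2),
\[
 \|(P_i-E_i)E_y\|\le\delta\quad\text{for all primitive }y,\qquad
 \|(P_i-E_i)P_j\|\le\delta\quad\text{for }j\ne i.
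\]
So $\|P_iE_y\|\le\delta+\delta^2$ whenever $e_i,y$ are members of a basis, and
then $\|P_iP_j\|\le2\delta+\delta^2$. Also $F_1E_y=F_1(P_1-E_1)E_y+F_1E_1E_y$ has
norm at most $\delta+c$ for every $y$. By conjugation the same holds for every
$F_{y'}E_y$. Finally, two vectors of the form $e_i\pm e_j$ with different
supports are members of a basis. The remaining cases therefore follow from
Lemma~\ref{density} and duality.
\end{proof}

\subsection{The induction}
Passing to an ultrapower, we may choose $V$ and a unit vector $f\in V$ with
$\Delta f=\lambda f$, where $\lambda=\lambda_n>0$. Put
\[
 m=\sum_i\|P_if\|^2 .
\]
Write $\Delta_{H_i}$, $\Delta_{R_i}$, $\Delta_{C_i}$ for the parts of $\Delta$
supported in the three subgroups. We have $\sum_i\Delta_{H_i}=(n-2)\Delta$ and
$\Delta_{H_i}\ge\lambda_{n-1}(1-P_i)$. Therefore
\begin{equation}\label{kac}
 \lambda_n\ge\frac{\lambda_{n-1}}{n-2}\,(n-m).
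\end{equation}
We will give two upper bounds for $m$. The first is effective when $\lambda$ is
well below $2n$.

\begin{prop}\label{first}
Suppose that $K>0$ satisfies $n/(2K)<1-c$ and $K_{n-1}+I_n(K)\le K$, where
\[
 I_n(K)=\frac{\Gamma_k}{2k}\cdot\frac{1-c}{(1-c-n/(2K))^2}.
\]
Then $K_n\le K$.
\end{prop}

\begin{proof}
Let $T_i$ be the operator $2-E_i-F_i$ on $\ran P_i$. By Lemma~\ref{angles},
$T_i\ge1-c$. Put $\varepsilon_i=\ip{(\Delta_{R_i}+\Delta_{C_i})f,f}$, so that
$\sum_i\varepsilon_i=2\lambda$. For $u\in\ran P_i$ we have
\[
 2kT_iu-\Delta u=(2k-\Delta_{R_i})(u-E_iu)+(2k-\Delta_{C_i})(u-F_iu).
\]
In the spectral picture for $R_i$, the operator $\Delta_{R_i}$ is multiplication
by $X$. By the Cauchy--Schwarz inequality and Lemma~\ref{measure}(3),
\[
 |\ip{f,(2k-\Delta_{R_i})(u-E_iu)}|^2
 \le\Gamma_k\ip{\Delta_{R_i}f,f}\,\|u-E_iu\|^2,
\]
and dually for $C_i$. Since $\Delta f=\lambda f$, we conclude that
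\begin{equation}\label{local}
 |\ip{f,(2kT_i-\lambda)u}|^2\le\Gamma_k\,\varepsilon_i\,\ip{T_iu,u}
 \qquad\text{for all }u\in\ran P_i .
\end{equation}

Suppose now that $K_n>K$, so that $\lambda<nk/K<2k(1-c)$. Take
$u=(2kT_i-\lambda)^{-1}P_if$ in \eqref{local}. The function
$s/(2ks-\lambda)^2$ decreases for $s\ge1-c$, so summing over $i$ gives
\[
 m\le\frac{2\Gamma_k\lambda(1-c)}{(2k(1-c)-\lambda)^2}.
\]
Inequality \eqref{kac} says that $K_n\le K_{n-1}+km/\lambda$. This is at most
$K_{n-1}+I_n(K)\le K$, a contradiction.
\end{proof}

For the second bound we need to set one subspace aside. Let $W\subset\sigma$
consist of the functions that depend only on the Hamming weight $j$. On such a
function $\phi$ the Laplacian acts by
\[
 (\Delta\phi)(j)=2j(n-j)\big(\phi(j)-\phi(j+1)\big)
 +2j(j-1)\big(\phi(j)-\phi(j-1)\big).
\]
In the coordinates $\phi(j+1)-\phi(j)$, with $1\le j\le n-1$, this is a
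tridiagonal matrix. It has the same diagonal as $M_n$, and the same products of
opposite off-diagonal entries. Hence the least eigenvalue of $\Delta$ on $W$ is
$\mu_n$, and
\[
 \lambda_n\le\mu_n.
\]

\begin{prop}\label{second}
Let $n\ge46$, and let $1<L\le L'\le k/4$ satisfy
\begin{equation}\label{step}
 L'-L\le\Big(1-\frac8k\Big)\frac{(2L-1)L'}{4L'^2+k}.
\end{equation}
If $\lambda_{n-1}\ge(n-2)(2-1/L)$, then $\lambda_n=\mu_n$ or
$\lambda_n\ge(n-1)(2-1/L')$.
\end{prop}

\begin{proof}
Suppose that both conclusions fail. Then $\lambda<\mu_n$, and $d=2k-\lambda$
satisfies $d>k/L'\ge4$. Decomposing $V$, we may assume that either $V$ does not
contain $\sigma$, or $V=\sigma$. In the latter case $f\perp W$. Put
\[
 t=\frac d{4k},\qquad\beta=\frac{d^2}{4k},\qquad
 m'=\sum_i\big(\|E_if\|^2+\|F_if\|^2\big),
\]
and consider the vector
\[
 z=\sum_iP_if+t\sum_{i\ne j}\sum_\pm
 \big(x_{ji}^{\pm1}E_if+x_{ij}^{\pm1}F_if\big).
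\]
We have $\sum_{j,\pm}x_{ji}^{\pm1}E_if=(2k-\Delta)E_if$, and dually for $F_i$.
Hence $\ip{f,z}=m+\beta m'$.

To estimate $\|z\|$, note that $x_{ji}^{\pm1}E_if\in\ran E_{e_i\pm e_j}$, that
$E_{-y}=E_y$, and dually. Group the summands of $z$ according to the projections
of Lemma~\ref{angles}. If $V$ does not contain $\sigma$, then every group of
type $E$ or $F$ has two terms. So the squared norms of all the groups add up to
at most $m+4kt^2m'=m+\beta m'$.

If $V=\sigma$, then $E_{e_i+e_j}=E_{e_i-e_j}$, and we merge the two groups;
likewise for $F$. Now $\ran E_y$ is spanned by the unit vector $v_y$ obtained by
centring and normalising the indicator function of $y\bmod2$. Write
$E_if=\alpha_iv_{e_i}$. Since $\sum_iv_{e_i}\in W$, we have $\sum_i\alpha_i=0$.
The merged group is $2t(\alpha_i+\alpha_j)v_{e_i+e_j}$, and
\[
 \sum_{i<j}4|\alpha_i+\alpha_j|^2=4(n-2)\sum_i|\alpha_i|^2\le4k\sum_i\|E_if\|^2.
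\]
The same argument works for $F$, with the functions $x\mapsto(-1)^{x\cdot y}$ in
place of indicators. So the bound $m+\beta m'$ holds in this case too.

The sum of the norms of all the summands of $z$ is at most
$\sqrt{nm}+2kt\sqrt{2nm'}$. Its square is at most
$(n+2nk)(m+\beta m')\le2n^2(m+\beta m')$. Lemma~\ref{angles} now gives
$\|z\|^2\le(1+6n^2\delta)(m+\beta m')$. As $|\ip{f,z}|\le\|z\|$, we obtain
\begin{equation}\label{bessel}
 m+\beta m'\le1+6n^2\delta .
\end{equation}
In particular $m\le2$.

We next compare $m'$ with $m$. Let $u_i$ be the component of $P_if$ orthogonal to
$\ran E_i+\ran F_i$. Then $T_iu_i=2u_i$, and \eqref{local} gives
\[
 \sum_i\|u_i\|^2\le\frac{12\lambda}{(4k-\lambda)^2}\le\frac6k .
\]
On $\ran E_i+\ran F_i$ we have $E_i+F_i\ge1-c$. So
$m'\ge(1-c)(m-6/k)\ge m-6/k-2c$. Now $\beta\ge4/k$, and
$\frac32kn^2\delta+2c\le2/k$ for $n\ge46$. Therefore \eqref{bessel} yields
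$(1+\beta)m\le1+8\beta/k$, whence
\[
 1-m\ge\Big(1-\frac8k\Big)\frac\beta{1+\beta}
 \ge\Big(1-\frac8k\Big)\frac k{4L'^2+k}.
\]
Finally, \eqref{kac} and \eqref{step} give
\[
 \frac{\lambda_n}k\ge\Big(2-\frac1L\Big)\Big(1+\frac{1-m}k\Big)
 \ge2-\frac1L+\frac{L'-L}{LL'}=2-\frac1{L'},
\]
a contradiction.
\end{proof}

\subsection{The tridiagonal matrix}

\begin{lem}\label{mu}
We have
\begin{enumerate}
\item $\mu_n\ge2n-8$ for $n\ge45$;
\item $\mu_n\ge2n-6-19.2/n$ for $n\ge125$;
\item $\mu_n\le2n-6-16/(n-5)$ for $n\ge200$.
\end{enumerate}
\end{lem}

\begin{proof}
The inequality $\mu_n>2n-6-2\tau$ holds if and only if all the pivots
$q_1,\dots,q_{n-1}$ of $\frac12M_n-(n-3-\tau)$ are positive. They are given by
\[
 q_j=(j-1)n+j+3+\tau-s_j,\qquad s_1=0,\qquad
 s_{j+1}=\frac{j(j+1)^2(n-j-1)}{q_j}.
\]
For (1) and (2), successive substitution shows that $q_1,\dots,q_6>0$, with the
following upper bounds.
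\[
\begin{array}{@{}lcccccc@{}}\toprule
 &s_2&s_3&s_4&s_5&s_6&s_7\\\midrule
 \tau=1,\ n\ge45&0.8(n-2)&n+1&48&43&49&61\\
 \tau=9.6/n,\ n\ge125&n-4.39+\tau&1.92(n-3)&2.25(n-4)&134&58&61\\\bottomrule
\end{array}
\]
Put $\eta_j=4/(j-6)+\tau/2$. We prove by induction that $s_j\le j^2+j+2+\eta_j$
and $q_j>0$ for $7\le j\le n-1$. The bound on $s_7$ is in the table. The bound on
$s_j$ gives $q_j\ge(j-1)(n-j-1)+\tau-\eta_j$, so it suffices to check that
\[
 (j^2+3j+4+\eta_{j+1})\big((j-1)(n-j-1)+\tau-\eta_j\big)>j(j+1)^2(n-j-1).
\]
Since $(j^2+3j+4)(j-1)=j(j+1)^2-4$, this is equivalent to
\[
 \frac{16(n-j-1)}{j-5}+\frac\tau2\big((j-1)n+3j+5+\eta_{j+1}\big)
 >\frac{4(j^2+3j+4+\eta_{j+1})}{j-6}.
\]
As $\eta_{j+1}\le2.5$, the right side is at most $4j+36+484/(j-5)$. With
$r=j-5\ge2$, it is therefore enough to have
\[
 \frac{16(n-6)-484}r+\frac{\tau n}2(r+4)>4r+72 .
\]
In case (1) this is clear. In case (2) it follows from
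$1420/r+0.8r\ge2\sqrt{1136}>52.8$.

For (3), take $\tau=8/(n-5)$. Then $s_2=n-4-2/(n-3)$ and $9<q_2\le9+10/(n-5)$.
Hence $s_3\ge2n-8.25$ and $q_3\le14.4$. If $q_3>0$, then
$s_4\ge\frac{10}3(n-4)$, and so $q_4<0$.
\end{proof}

\subsection{The Kazhdan constants}

\begin{thm}\label{typeA}
We have $K_6\le9.8$, $K_8\le11.6$, $K_9\le12.2$, and $K_n\le n/2+8$ for all
$n\ge4$. For $n\ge200$ we have $\lambda_n=\mu_n$.
\end{thm}

\begin{proof}
\emph{The range $n\le45$.} For $n=4,5$ we use Theorem~\ref{input}(1). Starting
from $K_5\le7.44$, we apply Proposition~\ref{first} with the following values.
\[
\begin{array}{@{}lccccc@{}}\toprule
 n&6&7&8&9&10\\\midrule
 K&9.8&10.9&11.6&12.2&13\\
 I_n(K)\le&2.32&1.1&0.67&0.59&0.52\\\bottomrule
\end{array}
\]
For $11\le n\le45$ take $K=n/2+8$. The hypotheses of the proposition, with
$I_n(K)\le\frac12$, follow from
\[
 (n+16)\sqrt{3/k}+(n+16)c\le16 .
\]
The two summands are at most $14.8$ and $1.2$ for $11\le n\le21$, and at most
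$15.93$ and $0.04$ for $22\le n\le45$.

\emph{The range $46\le n\le199$.} Let $L_n$ be the piecewise linear function of
$n$ with the breakpoints below. We claim that
\begin{equation}\label{claim}
 \lambda_n\ge(n-1)(2-1/L_n).
\end{equation}
For $n=45$ this follows from $K_{45}\le30.5$.
\[
\begin{array}{@{}lcccccc@{}}\toprule
 n&45&60&75&90&110&199\\
 L_n&1.9&2.95&4.9&8.2&14.4&48.3\\\midrule
 \text{next slope}\le&0.07&0.13&0.22&0.31&0.381\\
 \text{right side of \eqref{step}}\ge&0.074&0.133&0.223&0.314&0.387\\\bottomrule
\end{array}
\]
The last row is evaluated at the first step of each segment, with $L=L_{n-1}$
and $L'=L_n$. The right side of \eqref{step} equals
\begin{equation}\label{factors}
 \Big(1-\frac8k\Big)\cdot\Big(2-\frac1L\Big)\cdot\frac L{L'}\cdot
 \frac1{4+k/L'^2}.
\end{equation}
Along a segment $k/L_n$ decreases, and all four factors increase. So
\eqref{step} holds at every step.

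We have $L_n\le k/6$ for $n\le124$, and $L_n\le(n-5.8)/4$ for $125\le n\le199$.
Thus $L_n\le k/4$, and Lemma~\ref{mu} gives $\mu_n\ge k(2-1/L_n)$ throughout.
Hence both alternatives of Proposition~\ref{second} imply \eqref{claim}.

\emph{The range $n\ge200$.} Put $L_n=(n-5.8)/4$, which agrees with the above at
$n=199$. Assume \eqref{claim} for $n-1$, and take $L=L_{n-1}$ and
$L'=(n-5)/4=L+0.45$. The product \eqref{factors} exceeds $0.46$ at $n=200$, and
its factors increase with $n$. By Proposition~\ref{second}, either
$\lambda_n=\mu_n$ or
\[
 \lambda_n\ge k\Big(2-\frac4{n-5}\Big)=2n-6-\frac{16}{n-5}\ge\mu_n,
\]
using Lemma~\ref{mu}(3). In both cases $\lambda_n=\mu_n$. Lemma~\ref{mu}(2) now
gives \eqref{claim} for $n$, and the induction continues.

Finally, $L_n\ge(n+16)/32$ for $n\ge46$, so \eqref{claim} implies
$K_n\le n/2+8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We have $\kappa_n^2=\lambda_n/(n(n-1))$ and $\lambda_n=\mu_n$. An eigenvector in
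$W$ is invariant under permutations of coordinates, so all generators move it by
the same amount, and it attains $\kappa_n$. The two inequalities are
\eqref{claim} and Lemma~\ref{mu}(3).
\end{proof}

\section{Chevalley groups}\label{sec:chev}

We now prove Theorem~\ref{B}. The bound $\kappa^2\le2/n$ is \.Zuk's argument. The
group acts on the lines in the natural module, which has $n$ non-zero weights in
type $\ty A{n-1}$, and $2n$ in types $\ty Bn$, $\ty Cn$, $\ty Dn$. The
corresponding weight lines have infinite orbits. A generator moves at most one of
them in the first case, and at most two in the others. The indicator function of
the set of these lines is the required vector.

In type $\ty A{n-1}$ the other bound is Theorem~\ref{typeA}, since Kazhdan
constants do not decrease in quotients. In the remaining types we use subsystems
$\Psi\subset\Omega$ of type $\ty A{n-1}$ that are closed under addition of roots.
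Such a subsystem generates a quotient of $\SL_n(\Z)$, see \cite[Section 3]{KK}.
Hence $\Delta_\Psi=\sum_{\alpha\in\Psi}\Delta_\alpha$ satisfies
\begin{equation}\label{sub}
 \Delta_\Psi^2\ge\lambda_n\Delta_\Psi,\qquad\text{where }
 \lambda_n\ge\frac{2n(n-1)}{n+16}\ \text{ for }n\ge4.
\end{equation}

\begin{lem}\label{signs}
Let $\Omega$ be of type $\ty Bn$, $\ty Cn$ or $\ty Dn$, and let $\Delta_0$ be the
sum of $\Delta_\alpha$ over the roots $\pm e_i\pm e_j$ with $i\ne j$. Then
$\Delta_0^2\ge(2\lambda_n-16)\Delta_0$. In type $\ty Dn$ we may replace $16$
by $8$.
\end{lem}

\begin{proof}
For $w\in\{\pm1\}^n$ let $\Psi_w=\{w_ie_i-w_je_j:i\ne j\}$. For $i<j$ put
\[
 A_{ij}=\Delta_{e_i-e_j}+\Delta_{e_j-e_i},\qquad
 A'_{ij}=\Delta_{e_i+e_j}+\Delta_{-e_i-e_j}.
\]
Then $2\Delta_{\Psi_w}=\Delta_0+\sum_{i<j}w_iw_j(A_{ij}-A'_{ij})$. Averaging
\eqref{sub} over $w$ gives
\[
 \Delta_0^2+\sum_{i<j}(A_{ij}-A'_{ij})^2\ge2\lambda_n\Delta_0 .
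\]
For $0\le A,A'\le8$ we have $(A-A')^2\le2(A^2+A'^2)\le16(A+A')$. In type
$\ty Dn$ the two elements commute, and the factor $2$ is not needed.
\end{proof}

\subsection{Simply laced types}

\begin{lem}\label{laced}
If $\Omega$ is irreducible and simply laced, and contains $\Psi$ of type
$\ty A{n-1}$, then the spectral gap of $G$ is at least
$\lambda_n+0.2739\,(\gamma(\Omega)-n+2)$.
\end{lem}

\begin{proof}
Write $\Delta^2=\Sq+\Adj+\Op$, where $\Sq$ and $\Op$ collect the products
$\Delta_\alpha\Delta_\beta$ over proportional and orthogonal pairs, respectively.
Each term of $\Op$ is a product of commuting positive elements. The Weyl group is
transitive on roots and on subsystems of type $\ty A2$. Averaging \eqref{sub}
over the translates of $\Psi$ therefore gives
\[
 \Sq+\frac{n-2}{\gamma(\Omega)}\Adj+\Op'\ge\lambda_n\Delta .
\]
Here $\Op'$ has the same terms as $\Op$, with coefficients in $[0,1]$, so
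$\Op'\le\Op$. Apply Theorem~\ref{input}(2) to the remaining multiple of $\Adj$.
\end{proof}

The systems $\ty E6,\ty E7,\ty E8$ contain $\ty A5,\ty A7,\ty A8$, and
Theorem~\ref{typeA} gives $\lambda_6\ge3.06$, $\lambda_8\ge4.82$ and
$\lambda_9\ge5.9$. By Lemma~\ref{laced} the spectral gaps are at least $4.703$,
$7.559$ and $11.651$. Dividing $|\Omega|=72,126,240$ by these numbers yields the
entries of Table~\ref{tab}.

In type $\ty Dn$ we have $|\Omega|=2n(n-1)$. For $4\le n\le12$,
Lemma~\ref{laced} gives
\[
 \kappa^2\ge\frac1{n+16}+\frac{0.135(n-2)}{n(n-1)}\ge\frac2{n+34},
\]
because $n(n-1)\le0.135(n+16)(n+34)$ in this range. For $n\ge13$,
Lemma~\ref{signs} gives
\[
 \kappa^{-2}\le\frac n2+8+\frac{(n+16)^2}{n^2-3n-32}\le\frac n2+17 .
\]

\subsection{Types with double bonds}
Let $\Omega$ be of type $\ty Bn$ or $\ty Cn$ with $n\ge16$, and let $V$ have no
non-zero invariant vectors. The roots $\pm e_i\pm e_j$ with $i\ne j$ generate a
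subgroup $G_0$, which may have fixed vectors; let $Q$ be the projection onto
them. Let $v$ be a unit vector moved by at most $\varepsilon$ by every generator.
Lemma~\ref{signs} gives
\begin{equation}\label{G0}
 \|v-Qv\|^2\le\Big(\frac n2+8+\frac{2(n+16)^2}{n^2-5n-64}\Big)\varepsilon^2
 \le\Big(\frac n2+26.3\Big)\varepsilon^2 .
\end{equation}
It remains to bound $\|Qv\|$.

For $w\in\{\pm1\}^n$ let $y_i^w=x_\alpha(1)$, where $\alpha$ is the root that is
a positive multiple of $w_ie_i$. Let $N_w$ be generated by the elements
$x_{w_ie_i+w_je_j}(1)$ with $i\ne j$ and, in type $\ty Cn$, by the squares
$(y_i^w)^2$. Let $U_w=\ip{N_w,y_1^w,\dots,y_n^w}$, and let $L_w$ be the group
generated by $\Psi_w$. Chevalley's commutator formula shows the following:
\begin{itemize}
\item $N_w$ is contained in $G_0$, and is normalised by $U_w$ and $L_w$;
\item $U_w/N_w$ is abelian;
\item modulo $N_w$, conjugation by $x_{w_ie_i-w_je_j}(1)$ multiplies $y_j^w$ by
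 $(y_i^w)^{\pm1}$, and fixes the other $y_l^w$.
\end{itemize}
Hence the $y_i^w$ define an action of $\Z^n$ on the $N_w$-fixed vectors, and the
spectral measure of any $G_0$-fixed vector is $\SL_n(\Z)$-invariant.

Let $u\in\ran Q$ be a unit vector, and let $u_w$ be its projection onto the
$U_w$-fixed vectors. Note that $u_w$ is fixed by $L_w$ as well. Suppose that $w$
and $w'$ differ in one place. By Lemma~\ref{measure}(2), both $u_w$ and $u_{w'}$
are within $\delta_n$ of the projection of $u$ onto the vectors fixed by the
$n-1$ common elements $y_i^w=y_i^{w'}$. So $\|u_w-u_{w'}\|\le2\delta_n$.

Fix $w=(1,\dots,1)$. Every Steinberg generator lies in $L_{w'}$ or $U_{w'}$ for
some $w'$ that differs from $w$ in at most one place. It therefore moves $u_w$ by
at most $4\delta_n$. Theorem~\ref{input}(3) gives $\kappa^{-2}\le9n$, whence
\[
 \|u_w\|^2\le\rho:=\frac{144\,n}{2^n-1}.
\]
Expanding the square in Lemma~\ref{measure}(3), in dimension $n$, we find
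$\int X^{-1}d\nu\le(4n+3)/(4n^2)$. By the Cauchy--Schwarz inequality,
\[
 |\ip{v,u-u_w}|^2\le\frac{4n+3}{4n^2}\sum_i\|y_i^wv-v\|^2\le1.05\,\varepsilon^2 .
\]
Since $u$ was arbitrary, $\|Qv\|^2\le2.1\,\varepsilon^2+2\rho$. Together with
\eqref{G0}, this gives $1-2\rho\le(n/2+28.4)\varepsilon^2$. For $n\ge16$ we have
$\rho\le0.036$ and $n\rho\le0.57$, and so
\[
 \varepsilon^{-2}\le\frac n2+\frac{28.4+n\rho}{1-2\rho}\le\frac n2+32 .
\]
This completes the proof of Theorem~\ref{B}.\qed

\section{Replication}

The only computer-assisted statements we use are those quoted in
Theorem~\ref{input}. Of these, Theorem~\ref{A} needs only $K_5\le7.44$, which
starts the induction. All other numerical claims come from substituting into the
displayed formulae, and can be checked with a pocket calculator.

\end{document}
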